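# Rapid decay and a unique trace imply strict comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infinite-dimensional tracial C\*-algebra with rapid decay is selfless if and only if its trace is unique. Such an algebra is then simple and has strict comparison and stable rank one. No freeness, boundary action, spectral gap or exactness is assumed. In particular, every nontrivial C\*-simple group with rapid decay is C\*-selfless. The main tool is a noncommutative matching algorithm whose error decays like an arbitrarily large power of its complexity.

## 1. Introduction

Poznansky [Po] proved that three conditions on a countable linear group $\Gamma$ are equivalent: $C_r^*(\Gamma)$ is simple, it has a unique trace, and $\Gamma$ has no nontrivial amenable normal subgroup. The last two conditions are equivalent for all groups [BKKO].

The central question now concerns the structure of these simple algebras. Do they have stable rank one? Does the trace determine the comparison of positive elements, as it does for projections in a II$_1$ factor?

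Both properties follow from Robert's *selflessness* [R1]. A pair $(A,\tau)$ is selfless if the diagonal embedding of $A$ in a norm ultrapower extends to a state-preserving embedding of a nontrivial reduced free product $A*B$. Whether every nontrivial C\*-simple group has a selfless reduced C\*-algebra is Problem XCI of [STW].

### Previous results

The use of rapid decay in this subject goes back to [DHR]. Amrutam, Gao, Kunnawalkam Elayavalli and Patchell [AGKP] proved selflessness for groups that have rapid decay *and* are mixed-identity-free in a quantitative sense. This settled strict comparison for $C_r^*(\mathbb F_2)$. Their method was extended to certain higher-rank lattices [V1], twisted group algebras [RTV] and reduced free products [HKR].

Ozawa [Oz] gave dynamical criteria that do not need rapid decay and cover acylindrically hyperbolic groups with trivial finite radical. Vigdorovich [V2] added selflessness to Poznansky's equivalences for linear groups. The $q$-Gaussian algebras are treated in [Q1, Q2]. Each of these results uses specific structure of the group or algebra.

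For a general group with rapid decay and trivial amenable radical, C\*-simplicity was proved recently in [RD].

### New results

We show that, given rapid decay, uniqueness of the trace is the only further hypothesis needed.

Throughout, $A$ is a unital C\*-algebra, $\tau$ is a faithful tracial state, and $\|x\|_p=\tau(|x|^p)^{1/p}$. For a subspace $V\ni1$, let $V^n$ be the span of the products of $n$ elements of $V$, with $V^0=\mathbb C1$.

**Definition.** The pair $(A,\tau)$ has *rapid decay with exponent $s>0$* if there is a dense unital $*$-subalgebra $\mathcal A$ with the following property. For every finite-dimensional self-adjoint subspace $V\subset\mathcal A$ containing $1$, there is $C_V$ such that
$$\|x\|\le C_V(n+1)^s\|x\|_2\qquad(x\in V^n,\ n\ge0).$$

Rapid decay for a filtration in the sense of [HKR] implies this condition. So it holds for $C_r^*(\Gamma)$ whenever $\Gamma$ has property RD for some length function. It passes to $M_m(A)$ with the same exponent.

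Write $\precsim$ for Cuntz subequivalence, $T(A)$ for the set of tracial states, and $d_\sigma(a)=\lim_n\sigma(a^{1/n})$.

**Theorem A.** *Let $(A,\tau)$ be infinite-dimensional with rapid decay, and suppose that $\tau$ is its only tracial state. Then $A$ is simple and has strict comparison with respect to $\tau$:*
$$a,b\in M_m(A)_+,\quad d_\tau(a)<d_\tau(b)\quad\Longrightarrow\quad a\precsim b .$$
*Consequently $(A,\tau)$ is selfless, $A$ has stable rank one, and $\tau$ is its only normalized 2-quasitrace.*

Selflessness implies uniqueness of the trace, so this characterizes selflessness under rapid decay. The rapid decay hypothesis cannot simply be dropped, since there are simple monotracial C\*-algebras of stable rank greater than one [Vil].

**Theorem B.** *For a nontrivial discrete group $\Gamma$ with property RD, the following are equivalent.*

1. *$\Gamma$ has no nontrivial amenable normal subgroup.*
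2. *$C_r^*(\Gamma)$ has a unique tracial state.*
3. *$C_r^*(\Gamma)$ is simple.*
4. *$C_r^*(\Gamma)$ is selfless.*

*In this case $C_r^*(\Gamma,\omega)$ is selfless for every 2-cocycle $\omega\in Z^2(\Gamma,\mathbb T)$.*

The new assertions are the implication to (4) and its twisted version. They answer Problem XCI for all groups with rapid decay. This class includes all subgroups of cocompactly cubulated groups [CR] and of coarse median groups of finite rank [Bo]. We do not settle Problem XCI for arbitrary groups.

Theorem A also applies to the reduced algebras of the quantum groups $O_N^+$ for $N\ge3$ and $S_N^+$ for $N\ge8$. These have rapid decay and a unique trace by [Ve, VV, Br].

Both theorems rest on a comparison result that needs neither simplicity nor a unique trace.

**Theorem C.** *For every $s>0$ there is $\delta(s)>0$ with the following property. If $(A,\tau)$ has rapid decay with exponent $s$, and $a,b\in M_m(A)_+$ satisfy*
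$$\sup_{\sigma\in T(A)}d_\sigma(a)<\delta(s)\inf_{\sigma\in T(A)}d_\sigma(b),$$
*then $a\precsim b$.*

This is a form of the local weak comparison of [KR]. The exponent $s$ plays the role that nuclear dimension plays in Winter's regularity theorem [W].

### Method

We embed a small positive element into a much larger one by successive corrections. After $t$ corrections, the unmatched part has trace at most $\gamma^t$ and the embedding has approximate degree $O(D^t)$. Here $\gamma$ is exponentially small in a parameter $J$, while $D$ is polynomial in $J$. Rapid decay gives a polynomial lower bound for the trace of a nonzero unmatched part. For large $J$, that part must therefore vanish after finitely many steps.

The difficulty is that earlier corrections occupy space needed by later ones. We maintain a random *reserve* embedding and reroute it whenever it meets occupied space. The scheme is inspired by augmenting paths for measurable matchings [LN].

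## 2. Preliminaries

We use the following standard facts about Cuntz comparison; see [Rø].

- The set $\{a:a\precsim b\}$ is closed. In particular, $a\precsim b$ if $(a-\varepsilon)_+\precsim b$ for all $\varepsilon>0$.
- If $\|a-b\|<\varepsilon$, then $(a-\varepsilon)_+\precsim b$.
- If $0\le a\le b$, then $a\precsim b$. If $x\in\overline{bA}$, then $x^*x\precsim b$.
- We have $a+b\precsim a\oplus b$, with equivalence when $ab=0$.

Let $M=\pi_\tau(A)''\supset A$. For self-adjoint $h\in M$, let $\operatorname{rk}h$ be the trace of its support projection.

Fix a smooth function $\varphi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
$$F(t)=\frac t{1+t},\qquad N(z)=z(1+z^*z)^{-1/2}=(1+zz^*)^{-1/2}z .$$
Then $N(z)$ is a contraction, $N(z)^*N(z)=F(z^*z)$, and $N(z)N(z)^*\le zz^*$.

### Inequalities up to small rank

For self-adjoint $g,h\in M$, write $g\ge_r h$ if $g+k\ge h$ for some $k\in M_+$ with $\operatorname{rk}k\le r$. This relation is preserved by the maps $g\mapsto z^*gz$. It has three further properties.

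**(R1)** *If $g\ge_r\theta1$, then $\tau(1_{(-\infty,\theta)}(g))\le r$.* Otherwise the range of this spectral projection would contain a unit vector $\xi\in\ker k$, and then $\langle(g+k)\xi,\xi\rangle<\theta$.

**(R2)** *If $g,h\ge0$ and $g\ge_rh$, then $F(g)\ge_rF(h)$.* Indeed, $F$ is operator monotone, and the positive operator $F(g+k)-F(g)=(1+g)^{-1}k(1+g+k)^{-1}$ has rank at most $r$.

**(R3)** *If $Q$ is a projection and $K\in(QMQ)_+$, then $Q-K\ge_{2\tau(K)}Q/2$.* Take $k=(K-\frac12)_+$.

### Approximate degree

Fix $V$ as in the definition of rapid decay, and set
$$\ell(x)=\sup_{n\ge0}\,(n+1)\operatorname{dist}(x,V^n)\in[0,\infty].$$
This is a lower semicontinuous, $*$-invariant extended seminorm on $A$. It vanishes on scalars and is finite on each $V^n$.

The letter $C$ without a subscript denotes an absolute constant, which may change from line to line. In particular, $C$ never depends on $A$ or $V$.

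**Lemma 1.**

(a) *$\ell(xy)\le4(\|x\|\ell(y)+\ell(x)\|y\|)$. Hence a product of $n$ contractions $x_i$ has $\ell$ at most $(2n)^3\max_i\ell(x_i)$.*

(b) *Let $f$ be smooth, with $f,f',\dots,f^{(5)}$ bounded. For every self-adjoint contraction $h$, every $\Lambda\ge1$ and every $\theta\in\mathbb R$,*
$$\ell(f(\Lambda h+\theta))\le C_f\Lambda^5\ell(h),$$
*where $C_f$ depends only on $f$.*

(c) *If $\|z\|\le\Lambda$ and $\Lambda\ge1$, then $\ell(N(z))\le C\Lambda^{10}\ell(z)$.*

*Proof.* (a) Let $k=\lfloor n/2\rfloor$, and let $x',y'\in V^k$ be nearest points to $x,y$. Then $\|y'\|\le2\|y\|$, $x'y'\in V^n$ and $n+1\le2(k+1)$. Now use $xy-x'y'=x(y-y')+(x-x')y'$. The second assertion follows by repeatedly splitting the product in half.

(b) By (a) and the exponential series, $\ell(e^{ith})\le C\ell(h)$ for $|t|\le1$. By (a) again, $\ell(e^{ith})\le C(1+|t|)^3\ell(h)$ for all real $t$.

Multiply the function $\lambda\mapsto f(\Lambda\lambda+\theta)$ by a fixed smooth compactly supported function equal to $1$ on $[-1,1]$. The Fourier transform of the product is bounded by $C_f\Lambda^5(1+|t|)^{-5}$. Fourier inversion gives the claim.

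(c) The contraction $h=z^*z/\Lambda^2$ has $\ell(h)\le8\ell(z)/\Lambda$. Apply (b), with dilation $\Lambda^2$, to a fixed extension of $(1+t)^{-1/2}$ from $[0,\infty)$ to $\mathbb R$. Then apply (a). ∎

Rapid decay enters the proofs only through the next lemma.

**Lemma 2.** *Suppose $(A,\tau)$ has rapid decay with exponent $s$. There is $c_V>0$ such that every self-adjoint $v\in A$ with $\|v\|=1$ and $\ell(v)<\infty$ satisfies*
$$\operatorname{rk}v\ge c_V(1+\ell(v))^{-12s}.$$

*Proof.* Put $n=\lceil4\ell(v)\rceil$, and choose a self-adjoint $u\in V^n$ with $\|u-v\|\le\frac14$. Let $r=\operatorname{rk}v>0$ and $k=\lfloor\frac16\log_2(1/r)\rfloor$.

If $k\ge1$, then $\|v\|_{2k}\le r^{1/2k}\le\frac18$, so $\|u\|_{2k}\le\frac38$. Therefore
$$(3/4)^k\le\|u^k\|\le C_V(kn+1)^s\|u^k\|_2\le C_Vk^s(n+1)^s(3/8)^k .$$
It follows that $2^{k/2}\le C'_V(n+1)^s$, where $C'_V\ge1$ depends only on $C_V$ and $s$. This bound also holds for $k=0$. Since $1/r<2^{6k+6}$, the lemma follows. ∎

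## 3. The matching theorem

**Theorem 3.** *For every $s>0$ there is $\delta=\delta(s)>0$ with the following property. Let $(A,\tau)$ have rapid decay with exponent $s$, and let $k_1,\dots,k_q\in A$ satisfy*
$$a:=\sum_ik_i^*k_i\le1,\qquad b:=\sum_ik_ik_i^*\le\delta .$$
*Then $(a-\frac12)_+\precsim b$.*

It is essential that $\delta$ depends neither on $q$ nor on the degrees of the $k_i$.

### 3.1. Set-up

Let $J\ge4$ be an integer, to be chosen in §3.4 in terms of $s$ alone. Put
$$\gamma=2^{3-J},\qquad\eta=2^{53}\delta,$$
and take $\delta>0$ so small that
$$\delta\le2^{-113},\qquad4J^3\sqrt\eta\le2^{1-J},\qquad2^{12}J^3\eta\le\gamma. \tag{1}$$

We may assume that, for some $V$, all $\ell(k_i)$ are finite. To see this, fix $\varepsilon>0$. Approximate the $k_i$ by elements $k_i'\in\mathcal A$ whose associated sums satisfy
$$a'\le1,\qquad b'\le\delta,\qquad\|a'-a\|<\varepsilon,\qquad\|b'-b\|<\varepsilon.$$
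Let $\psi:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,\varepsilon]$ and one on $[2\varepsilon,\infty)$. Put $k_i''=\psi(b')k_i'$.

If $V$ contains the $k_i'$, then $\ell(k_i'')<\infty$ by Lemma 1. The new sums satisfy $a''\le1$, $b''\le\delta$ and $b''\precsim(b'-\varepsilon)_+\precsim b$. Also $\|k_i''-k_i'\|^2\le2\varepsilon$, so $a''\to a$ as $\varepsilon\to0$. It therefore suffices to treat the $k_i''$.

Fix such a $V$, and put
$$I=\overline{bA},\qquad P=1_{[1/4,1]}(a)\in M .$$
The closed right ideal $I$ contains every $k_i$. If $x,y\in I$ and $g$ is continuous, then $g(xx^*)y\in I$, because $g(xx^*)\in\mathbb C1+I$.

All random elements below take finitely many values. For a random element $y$, let $\ell(y)$ be the maximum of $\ell$ over its values.

Let $\zeta_1,\dots,\zeta_q$ be independent and uniformly distributed on the fourth roots of unity, and put $G=\sum_i\zeta_ik_i$. Then $\mathbb E\,G^*G=a$, $\mathbb E\,GG^*=b$, and
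$$\mathbb E(G^*G)^2=a^2+\sum_{i\ne j}k_i^*k_jk_j^*k_i\le a^2+\delta a\le2a .$$
Since $F(t)\ge t-t^2$, the random contraction $Y=N(G/2)\in I$ satisfies
$$\mathbb E\,Y^*Y\ge a/8\ge P/32,\qquad\mathbb E\,YY^*\le\delta,\qquad\ell(Y)<\infty. \tag{2}$$

We work with two kinds of objects.

- A *matching* is a nonrandom contraction $x\in I$ with $x=xP$.
- A *reserve* is a random contraction $y\in I$ with $P(\mathbb E\,y^*y)P\ge P/2$ and $\mathbb E\,yy^*\le\eta$.

The space *occupied* by $x$, and its *collision* with $y$, are
$$e(x)=1_{[1/32,1]}(xx^*),\qquad\kappa(x,y)=\tau\big(e(x)\,\mathbb E\,yy^*\big).$$

### 3.2. Rerouting the reserve

**Lemma 4.** *Let $x$ be a matching and $y$ a reserve, or let $x=y=0$. Then there is a reserve $y'$ with*
$$\kappa(x,y')\le\eta\,\kappa(x,y),\qquad\ell(y')\le C\big(\ell(x)+\ell(y)+\ell(Y)\big).$$

*Proof.* Put $w=\varphi(16xx^*)$. Then $e(x)w=0$ and $w^2+\frac12xx^*\ge2^{-7}$. Take $y$, $Y$ and a uniform sign $\epsilon$ to be independent, and define
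$$z=(\epsilon w+yx^*)Y\in I,\qquad\|z\|\le2 .$$
Thus $z$ first applies $Y$. The part that lands in occupied space is sent back by $x^*$ and then forward by $y$.

Averaging over $\epsilon$ removes the cross terms. Since $x=xP$, we have $x(\mathbb E\,y^*y)x^*\ge\frac12xx^*$. Hence (2) gives
$$\mu:=\mathbb E\,z^*z\ge\mathbb E\,Y^*\big(w^2+\tfrac12xx^*\big)Y\ge2^{-12}P \tag{3}$$
and
$$\mathbb E\,zz^*\le\delta\,(w^2+\mathbb E\,yy^*)\le2\delta. \tag{4}$$

It remains to improve the constant $2^{-12}$ to $\frac12$. Let $n=2^{38}$, let $z_1,\dots,z_n$ be independent copies of $z$, and put
$$Z=n^{-1/2}\sum_jz_j,\qquad y'=N(2^7Z)\in I .$$
We have
$$Z^*Z-\mu=\frac1n\sum_j(z_j^*z_j-\mu)+\frac1n\sum_{i\ne j}z_i^*z_j .$$
The terms of the first sum are independent, centered, and of norm at most $4$. For a fixed unit vector $\xi$ and $i\ne j$, independence and (4) give $\mathbb E\|z_i^*z_j\xi\|^2\le8\delta$. So by (1),
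$$\big(\mathbb E\|(Z^*Z-\mu)\xi\|^2\big)^{1/2}\le4n^{-1/2}+n\sqrt{8\delta}\le2^{-16}.$$
Apply the resolvent identity, with the nonrandom resolvent on the right. It yields
$$\big\|\mathbb E(1+2^{14}Z^*Z)^{-1}-(1+2^{14}\mu)^{-1}\big\|\le\tfrac14 .$$
By (3), $(1+2^{14}\mu)^{-1}\le(1+4P)^{-1}$. Since $1-y'^*y'=(1+2^{14}Z^*Z)^{-1}$, we obtain
$$P(\mathbb E\,y'^*y')P\ge\big(1-\tfrac14-\tfrac15\big)P\ge P/2 .$$

Next, $y'y'^*\le2^{14}ZZ^*\le2^{14}\sum_jz_jz_j^*$. By (4),
$$\mathbb E\,y'y'^*\le2^{52}\delta\,(w^2+\mathbb E\,yy^*)\le\eta .$$
So $y'$ is a reserve. Because $e(x)w=0$, the first inequality in this display also gives the collision bound. Finally, $n$ is an absolute constant, so Lemma 1 gives the bound on $\ell(y')$. ∎

### 3.3. Augmenting the matching

**Lemma 5.** *Let $f,\tilde f\in C^*(a)$ be positive contractions with $f=fP$ and $f\tilde f=\tilde f$. Let $x$ be a matching and $y$ a reserve such that*
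$$x^*x\ge_rf^2/2,\qquad\kappa(x,y)\le\eta r .$$
*Then there is a matching $x'$ with*
$$x'^*x'\ge_{\gamma r}\tilde f^2/2,\qquad\kappa(x',y)\le2^{12}J^3\eta r,$$
$$\ell(x')\le CJ^{17}\big(\ell(x)+\ell(y)+\ell(f)+\ell(\tilde f)\big).$$

*Proof.* **Step 1: the unmatched part and the free space.** Put
$$H=x^*x+1-f^2,\qquad v=\varphi(H),\qquad Q=1_{[0,1/2)}(H).$$
Then $0\le H\le2$ and $H\ge_r\frac12$, so $\tau(Q)\le r$ by (R1). Also $Q\le P$, because $H(1-P)=1-P$. Functional calculus gives $v=vQ$ and $H+v^2\ge\frac14$.

Put
$$e=e(x),\qquad x^\circ=(1-\varphi(4xx^*))x,\qquad w=\varphi(8xx^*).$$
Again by functional calculus,
$$wx^\circ=0,\qquad x^{\circ*}x^\circ\ge x^*x-\tfrac18,\qquad x^\circ x^{\circ*}\le e,\qquad1-w^2\le e. \tag{5}$$

**Step 2: $J$ samples of the reserve embed most of $Q$ in the free space.** Let $y_1,\dots,y_J$ be independent copies of $y$. Define
$$S=\sum_jy_j,\qquad B_j=Qy_j^*y_jQ,\qquad O=\sum_{i\ne j}Qy_i^*y_jQ,$$
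$$\Pi=(Q-B_J)\cdots(Q-B_1).$$
Since $0\le B_j\le Q\le P$, we have $\mathbb E(Q-B_j)^2\le\mathbb E(Q-B_j)\le Q/2$. By independence,
$$\mathbb E\,\Pi^*\Pi\le2^{-J}Q .$$

Telescoping gives $Q-\Pi=\sum_j(Q-B_J)\cdots(Q-B_{j+1})B_j$. Hence $\|\xi\|\le\|\Pi\xi\|+\sum_j\|B_j\xi\|$ for $\xi$ in the range of $Q$. Using $B_j^2\le B_j$, we get
$$Q\le2\Pi^*\Pi+2J\sum_jB_j .$$
By (5),
$$\sum_jB_j=QS^*SQ-O\le QS^*w^2SQ+QS^*eSQ+|O|.$$
Combining the last two displays,
$$2J\,QS^*w^2SQ\ge Q-K,\qquad K:=2\Pi^*\Pi+2J\big(QS^*eSQ+|O|\big).$$

We estimate the trace of $K\in(QMQ)_+$. Since $SS^*\le J\sum_jy_jy_j^*$,
$$\mathbb E\,\tau(S^*eS)\le J^2\kappa(x,y)\le J^2\eta r .$$
For $i\ne j$, independence gives $\mathbb E\|y_i^*y_jQ\|_2^2\le\eta r$. By Cauchy–Schwarz, $\mathbb E\,\tau(|O|)\le J^2\sqrt\eta\,r$. So by (1),
$$\mathbb E\,\tau(K)\le(2^{1-J}+4J^3\sqrt\eta)\,r\le\gamma r/2 .$$
Fix an outcome with $\tau(K)\le\gamma r/2$. From now on $S$ is nonrandom, and (R3) gives
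$$QS^*w^2SQ\ge_{\gamma r}\frac Q{4J}. \tag{6}$$

**Step 3: the new matching.** Put
$$X=x^\circ+wSv\in I,\qquad x'=N\big(\sqrt{32J}\,X\tilde f\big).$$
Since $\tilde f=\tilde fP$, the element $x'$ is a matching. By (5), (6) and $H+v^2\ge\frac14$,
$$X^*X=x^{\circ*}x^\circ+vS^*w^2Sv\ \ge_{\gamma r}\ \frac{x^{\circ*}x^\circ+v^2}{4J}\ \ge\ \frac{\frac18-(1-f^2)}{4J}.$$
As $(1-f^2)\tilde f=0$, this gives $32J\,\tilde fX^*X\tilde f\ge_{\gamma r}\tilde f^2$. By (R2),
$$x'^*x'\ge_{\gamma r}F(\tilde f^2)\ge\tilde f^2/2 .$$

For the collision, (5) gives
$$e(x')\le32\,x'x'^*\le2^{10}J\,XX^*\le2^{11}J\,\big(e+wSv^2S^*w\big).$$
We have $\tau(wSv^2S^*w)\le J^2r$ and $\mathbb E\,yy^*\le\eta$. Therefore
$$\kappa(x',y)\le2^{11}J(\eta r+J^2\eta r)\le2^{12}J^3\eta r .$$

Finally, let $\Sigma=\ell(x)+\ell(y)+\ell(f)+\ell(\tilde f)$. The element $\sqrt{32J}\,X\tilde f$ has norm at most $12J^{3/2}$. By Lemma 1(a) and (b), its seminorm $\ell$ is at most $CJ^{3/2}\Sigma$. Lemma 1(c) now gives $\ell(x')\le CJ^{17}\Sigma$. ∎

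### 3.4. Proof of Theorem 3

For $t\ge0$ put $f_t=\varphi\big(2^{t+1}(\frac12-a)\big)$. As a function of $a$, it vanishes on $[0,\frac12-2^{-t-2}]$ and equals $1$ on $[\frac12-2^{-t-3},1]$. Thus
$$f_t=f_tP,\qquad f_tf_{t+1}=f_{t+1},\qquad\ell(f_t)\le C\,32^t\ell(a).$$

We construct matchings $x_t$ and reserves $y_t$ such that
$$x_t^*x_t\ge_{\gamma^t}f_t^2/2,\qquad\kappa(x_t,y_t)\le\eta\gamma^t. \tag{7}$$
Take $x_0=0$, and obtain $y_0$ from Lemma 4 with $x=y=0$. Then (7) holds for $t=0$.

Given $x_t$ and $y_t$, apply Lemma 5 with $f=f_t$, $\tilde f=f_{t+1}$ and $r=\gamma^t$ to obtain $x_{t+1}$. Then apply Lemma 4 to $(x_{t+1},y_t)$ to obtain $y_{t+1}$. By (1),
$$\kappa(x_{t+1},y_{t+1})\le\eta\cdot2^{12}J^3\eta\gamma^t\le\eta\gamma^{t+1}.$$
This proves (7) for all $t$.

The two lemmas show that $L_t=\ell(x_t)+\ell(y_t)$ satisfies
$$L_{t+1}\le CJ^{17}\big(L_t+32^t\ell(a)+\ell(Y)\big).$$
Hence $L_t=O(D^t)$ with $D=C_*J^{17}$, where $C_*\ge32$ is an absolute constant. The constant implicit in $O(D^t)$ depends on the $k_i$, but $D$ does not. We now choose $J$, depending only on $s$, so that
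$$\gamma D^{12s}=2^{3-J}(C_*J^{17})^{12s}<1. \tag{8}$$

Put $H_t=x_t^*x_t+1-f_t^2$ and $v_t=\varphi(H_t)$. By (7) and (R1), $\operatorname{rk}v_t\le\gamma^t$. By Lemma 1, $\ell(v_t)=O(D^t)$. So Lemma 2 and (8) rule out $\|v_t\|=1$ for large $t$. For such $t$ we must have $H_t\ge\frac14$.

Let $g=(a-\frac12)_+$. Since $(1-f_t^2)g=0$,
$$g^2/4\le gH_tg=(x_tg)^*(x_tg).$$
As $x_tg\in\overline{bA}$, we conclude that $g\precsim b$. ∎

## 4. Averaging

To apply Theorem 3, we need to turn inequalities between traces into operator inequalities. The following argument adapts the entropy method for random walks [KV].

**Proposition 6.** *Let $(A,\tau)$ have rapid decay. Let $h\in A$ be self-adjoint, and let $\alpha>\max_{\sigma\in T(A)}\sigma(h)$. Then some convex combination of unitary conjugates of $h$ is at most $\alpha1$.*

*Proof.* By approximation and scaling, assume $h\in\mathcal A$ and $\|h\|\le1$. Choose $\varepsilon>0$ with $\max_\sigma\sigma(h)<\alpha-2\varepsilon$.

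A state invariant under conjugation by $e^{ik}$ for every self-adjoint $k\in\mathcal A$ is a trace. By weak\* compactness of the state space, there are therefore $\theta>0$ and unitaries $u_1=1,u_2,\dots,u_m$ of this form such that every state $\omega$ satisfies
$$\max_j\|\omega\circ\operatorname{Ad}u_j-\omega\|\le\theta\quad\Longrightarrow\quad\omega(h)\le\alpha-2\varepsilon. \tag{9}$$
By Lemma 1(b), we can choose $V$ so that $\ell(h)$ and all $\ell(u_j)$ are finite. Define
$$\Psi(x)=\frac1m\sum_ju_j^*xu_j,\qquad h_T=\frac1T\sum_{t=0}^{T-1}\Psi^t(h).$$
By Lemma 1(a), $\ell(h_T)=O(T^3)$. We claim that $h_T\le\alpha$ for large $T$.

Suppose $h_T\not\le\alpha$. Fix a smooth $g:\mathbb R\to[0,1]$, independent of $T$, that vanishes on $(-\infty,\alpha-\varepsilon]$ and equals $1$ on $[\alpha,\infty)$. Then $g(h_T)$ has norm one. Let $p$ be its support projection. By Lemmas 1 and 2,
$$\log(1/\tau(p))=O(\log T).$$

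Define positive invertible elements of $M$ of trace one by
$$\rho_0=\Big(1-\frac1T\Big)\frac p{\tau(p)}+\frac1T,\qquad\rho_{t+1}=\frac1m\sum_ju_j\rho_tu_j^*,\qquad\bar\rho=\frac1T\sum_{t=0}^{T-1}\rho_t .$$
Since $ph_T\ge(\alpha-\varepsilon)p$,
$$\tau(\bar\rho h)=\tau(\rho_0h_T)\ge\alpha-\varepsilon-2/T. \tag{10}$$

Put $\mathcal E_t=\tau(\rho_t\log\rho_t)$. Then $\mathcal E_t\ge0$ by Jensen's inequality, and $\mathcal E_0\le\log\|\rho_0\|=O(\log T)$. The noncommutative Pinsker inequality [HOT] states that such densities satisfy
$$\tau\big(\rho(\log\rho-\log\rho')\big)\ge\tfrac12\|\rho-\rho'\|_1^2 .$$
Apply it with $\rho=u_j\rho_tu_j^*$ and $\rho'=\rho_{t+1}$, and average over $j$. This gives
$$\mathcal E_t-\mathcal E_{t+1}\ge\frac1{2m}\sum_j\|u_j\rho_tu_j^*-\rho_{t+1}\|_1^2 .$$
Sum over $t<T$. Using $u_1=1$, the triangle inequality and Cauchy–Schwarz, we obtain
$$\max_j\|u_j\bar\rho u_j^*-\bar\rho\|_1=O\big(\sqrt{(\log T)/T}\big).$$
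For large $T$, (9) therefore applies to the state $\omega=\tau(\bar\rho\,\cdot)$. This contradicts (10). ∎

## 5. Proofs of the main theorems

### Proof of Theorem C

Let $\delta=\delta(s)$ be as in Theorem 3. Replacing $A$ by $M_m(A)$ and scaling, assume that $a,b\in A$ are positive contractions. Choose $\alpha,\beta>0$ with
$$\sup_\sigma d_\sigma(a)<\alpha,\qquad\beta<\inf_\sigma d_\sigma(b),\qquad\alpha\le\delta\beta .$$

Fix $\varepsilon>0$ and put $f=\min(a/\varepsilon,1)$. Then $\sigma(f^2)\le d_\sigma(a)<\alpha$ for every $\sigma\in T(A)$. By compactness of $T(A)$, some $g=b^{1/n}$ satisfies $\sigma(g^2)>\beta$ for every $\sigma$.

Proposition 6, applied to $f^2$ and to $-g^2$, gives convex combinations of unitary conjugates with
$$\sum_j\mu_jw_jf^2w_j^*\le\alpha,\qquad c:=\sum_i\lambda_iu_i^*g^2u_i\ge\beta .$$
Set $k_{ij}=(\lambda_i\mu_j)^{1/2}\,gu_ic^{-1/2}w_jf$. Then
$$\sum_{i,j}k_{ij}^*k_{ij}=f^2\le1,\qquad\sum_{i,j}k_{ij}k_{ij}^*\le\frac\alpha\beta\,g^2\le\delta .$$
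By Theorem 3,
$$(a-\varepsilon)_+\precsim(f^2-\tfrac12)_+\precsim g^2\precsim b .$$
Since $\varepsilon$ was arbitrary, $a\precsim b$. ∎

### Proof of Theorem A

**Simplicity.** If $h\in A_+$ is nonzero, then $\tau(h)>0$. By Proposition 6 applied to $-h$, some convex combination of unitary conjugates of $h$ is invertible. Hence $A$ is simple.

**Strict comparison.** The hypotheses pass to matrix algebras, so let $a,b\in A_+$ with $d_\tau(a)<d_\tau(b)$. Since $\tau$ is the unique trace and $A$ is infinite-dimensional, $M$ is a II$_1$ factor.

We first find $b_0,b_1\in A_+$ such that
$$b_0\oplus b_1\precsim b,\qquad d_\tau(b_0)>d_\tau(a),\qquad b_1\ne0 .$$
If $0$ is an accumulation point of the spectrum of $b$, take $b_0=(b-\theta)_+$ for small $\theta>0$. Let $b_1$ be a nonzero positive function of $b$ supported in $(0,\theta)$.

Otherwise $b$ is Cuntz equivalent to a nonzero projection $p\in A$. The corner $pAp$ is weakly dense in $pMp$, hence infinite-dimensional. So it contains infinitely many pairwise orthogonal positive elements of norm one. One of them, $c$, satisfies $d_\tau(c)<\tau(p)-d_\tau(a)$. Take $b_0=(p/2-c)_+$ and $b_1=(c-p/2)_+$.

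By comparison of projections in $M$, there is $z\in M$ with $z^*z=a$ whose range lies under the support of $b_0$. Such a $z$ is a $\|\cdot\|_2$-limit of elements $b_0^{1/n}x'$ with $x'\in A$. So there are $x\in\overline{b_0A}$ with $\|a-x^*x\|_1$ arbitrarily small.

Fix $\varepsilon>0$ and put $h=(a-x^*x-\varepsilon)_+$. Since $d_\tau(h)\le\|a-x^*x\|_1/\varepsilon$, we can choose $x$ so that $d_\tau(h)<\delta(s)\,d_\tau(b_1)$. Theorem C then gives $h\precsim b_1$.

We have $a-\varepsilon\le x^*x+h$. Multiplying on both sides by $(a-\varepsilon)_+$ shows that $(a-\varepsilon)_+\precsim x^*x+h$. Hence
$$(a-\varepsilon)_+\precsim x^*x\oplus h\precsim b_0\oplus b_1\precsim b .$$
Since $\varepsilon$ was arbitrary, $a\precsim b$.

**Selflessness.** By [R2, Theorem 1.1], an infinite-dimensional, simple, unital, monotracial C\*-algebra with strict comparison with respect to its trace is selfless. By [R1, Theorem 3.1], a tracial selfless C\*-algebra is simple, has stable rank one, and has a unique normalized 2-quasitrace. ∎

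### Proof of Theorem B

The equivalence (1)⇔(2) is in [BKKO], the implication (3)⇒(1) is in [PS], and (4)⇒(3) is in [R1]. If (1) and (2) hold, then $\Gamma$ is infinite, and Theorem A gives (4).

For a 2-cocycle $\omega$ and a finitely supported function $f$ on $\Gamma$, we have $\|\lambda_\omega(f)\|\le\|\lambda(|f|)\|$. So $C_r^*(\Gamma,\omega)$, with its canonical faithful trace, has rapid decay. When $\Gamma$ is C\*-simple, this trace is unique by [BK]. Theorem A applies again. ∎

## References

[AGKP] T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli, G. Patchell, *Strict comparison in reduced group C\*-algebras*, Invent. Math. 242 (2025).

[BK] R. S. Bryder, M. Kennedy, *Reduced twisted crossed products over C\*-simple groups*, Int. Math. Res. Not. (2018).

[BKKO] E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, *C\*-simplicity and the unique trace property for discrete groups*, Publ. Math. IHÉS 126 (2017).

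[Bo] B. Bowditch, *Embedding median algebras in products of trees*, Geom. Dedicata 170 (2014).

[Br] M. Brannan, *Reduced operator algebras of trace-preserving quantum automorphism groups*, Doc. Math. 18 (2013).

[CR] I. Chatterji, K. Ruane, *Some geometric groups with rapid decay*, Geom. Funct. Anal. 15 (2005).

[DHR] K. Dykema, U. Haagerup, M. Rørdam, *The stable rank of some free product C\*-algebras*, Duke Math. J. 90 (1997).

[HKR] B. Hayes, S. Kunnawalkam Elayavalli, L. Robert, *Selfless reduced free product C\*-algebras*, arXiv:2505.13265.

[HOT] F. Hiai, M. Ohya, M. Tsukada, *Sufficiency, KMS condition and relative entropy in von Neumann algebras*, Pacific J. Math. 96 (1981).

[KR] E. Kirchberg, M. Rørdam, *Central sequence C\*-algebras and tensorial absorption of the Jiang–Su algebra*, J. Reine Angew. Math. 695 (2014).

[KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).

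[LN] R. Lyons, F. Nazarov, *Perfect matchings as IID factors on non-amenable groups*, European J. Combin. 32 (2011).

[Oz] N. Ozawa, *Proximality and selflessness for group C\*-algebras*, preprint (2025).

[Po] T. Poznansky, *Characterization of linear groups whose reduced C\*-algebras are simple*, arXiv:0812.2486.

[PS] W. Paschke, N. Salinas, *C\*-algebras associated with free products of groups*, Pacific J. Math. 82 (1979).

[Q1] *Simplicity of q-Gaussian C\*-algebras*, arXiv:2606.10723.

[Q2] *A new characterisation of selflessness*, arXiv:2610.32395.

[R1] L. Robert, *Selfless C\*-algebras*, Adv. Math. (2025).

[R2] L. Robert, *Strict comparison and selflessness*, arXiv:2609.15776.

[RD] *Groups with rapid decay and trivial amenable radical are C\*-simple*, arXiv:2610.08891.

[Rø] M. Rørdam, *On the structure of simple C\*-algebras tensored with a UHF-algebra, II*, J. Funct. Anal. 107 (1992).

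[RTV] S. Raum, H. Thiel, E. Vilalta, *Strict comparison for twisted group C\*-algebras*, arXiv:2505.18569.

[STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, preprint (2025).

[V1] I. Vigdorovich, *Structural properties of reduced C\*-algebras associated with higher-rank lattices*, arXiv:2503.12737.

[V2] I. Vigdorovich, *Selfless reduced C\*-algebras of linear groups*, arXiv:2602.10616.

[Ve] R. Vergnioux, *The property of rapid decay for discrete quantum groups*, J. Operator Theory 57 (2007).

[Vil] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).

[VV] S. Vaes, R. Vergnioux, *The boundary of universal discrete quantum groups, exactness, and factoriality*, Duke Math. J. 140 (2007).

[W] W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).
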